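# Entire curves in complements of anticanonical divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complement of any smooth, or simple normal crossing, hypersurface of degree $\le n+1$ in $\mathbb P^n$ contains an entire curve with dense image. More generally, let $D$ be a simple normal crossing anticanonical divisor on a Fano manifold $X$ which is homogeneous or has Picard number one. We show that every holomorphic disc in $X\setminus D$ is a limit of entire curves in $X\setminus D$ passing through any prescribed countable set. This is derived from a study of rational curves which meet $D$ at only two points. A trace argument shows that their tangent directions generate the tangent bundle under Lie brackets, and a gluing procedure turns chains of such curves into entire curves.

**MSC2020:** Primary 32H30. Secondary 32Q45, 32Q56, 14J45.

**Keywords:** entire curves, log Calabi–Yau pairs, rational curves with tangency conditions, Runge approximation.

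## 1. Introduction

An entire curve in a complex manifold is a non-constant holomorphic map of $\mathbb C$ into it. The logarithmic Green–Griffiths–Lang conjecture predicts that no entire curve in $\mathbb P^n\setminus D$ is Zariski dense if $D$ is a simple normal crossing hypersurface of degree $\ge n+2$. In the opposite direction, Campana's conjectures on special pairs [3] predict that Zariski dense entire curves exist whenever $\deg D\le n+1$. The critical case is $\deg D=n+1$, where the logarithmic canonical class vanishes.

The latter prediction is evident for unions of hyperplanes. For $n=2$ it follows from the work of Buzzard and Lu [2], who showed that the complement is dominable by $\mathbb C^2$. For compact rationally connected manifolds, dense entire curves were constructed by Campana and Winkelmann [4]. To our knowledge, the case of a smooth hypersurface of degree $n+1$ has remained open for $n\ge3$, starting with quartic surfaces in $\mathbb P^3$.

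We settle this question in all dimensions, with no genericity assumption on the hypersurface (Theorem 2.2). The result follows from an approximation theorem which holds for a wider class of Fano manifolds (Theorem 2.1).

The main difficulty is the scarcity of rational curves. No affine line in the complement passes through a very general point, and only finitely many copies of $\mathbb C^*$ of each degree do. The new ingredient is Proposition 3.1: the tangent directions of these few curves span all the tangent directions of minimal rational curves of the ambient manifold.

Several earlier ideas enter the proof. Lines meeting a hypersurface at two points were used by Zaidenberg [12] to disprove hyperbolicity. The deformation theory in Lemma 3.1 is standard, *cf.* Chen–Zhu [5] and Keel–Yu [10]. The distribution spanned by minimal rational curves comes from Hwang and Mok [9]. Lemma 4.1 is a parametric form of the Chow–Rashevskii theorem. Sprays and their gluing go back to Gromov [8] and Forstnerič [6]. Alarcón and Forstnerič [1] deduced approximation theorems from the existence of spanning tubes of lines. Our families of curves need not fit together into such tubes, so we use them one at a time, in parallel strips.

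Section 2 contains the statements. Section 3 treats rational curves with two boundary points, and Section 4 the extension of holomorphic maps. The main theorems are proved in Section 5, and two further consequences are given in Section 6.

## 2. Density and approximation: statement of results

### 2.1. Pairs under consideration

An *anticanonical pair* $(X,D)$ consists of a complex Fano manifold $X$ of dimension $n$ and a reduced simple normal crossing divisor $D=D_1+\dots+D_k\in|-K_X|$. Put
$$U=X\setminus D,\qquad \mathcal T=T_X(-\log D).$$
The variety $U$ is affine, and $\det\mathcal T$ is trivial. Distances in $U$ are measured in a fixed complete Riemannian metric.

A point is *very general* if it lies outside a suitable countable union of proper algebraic subsets.

### 2.2. Unbreakable classes

A non-constant morphism $f:\mathbb P^1\to X$ is *free* if $f^*T_X$ is globally generated. We use the following facts [11, Section II.3]:

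- the deformations of a free curve cover a Zariski open subset of $X$;
- a general deformation of a free curve avoids any given algebraic subset of codimension $\ge2$;
- every rational curve through a very general point is free.

Call $\beta\in H_2(X;\mathbb Z)$ *unbreakable* if it is the class of a free curve, but is not the sum of the class of a free curve and a non-zero effective class.

Unbreakable classes span $H_2(X;\mathbb Q)$ in each of the following cases.

1. $X$ has Picard number one. Take a free curve of minimal degree; free curves exist because Fano manifolds are uniruled.
2. $X$ is rational homogeneous. Take the Schubert curves, which freely generate the semigroup of effective classes.
3. $X$ is a product of manifolds of the first two kinds.

### 2.3. Main results

**Theorem 2.1.** *Let $(X,D)$ be an anticanonical pair such that the unbreakable classes span $H_2(X;\mathbb Q)$. Let $E\subset U$ be a countable set, and let $f$ be a holomorphic map from a neighborhood of the closed unit disc $\overline\Delta$ to $U$. Then $f|_{\overline\Delta}$ is a uniform limit of holomorphic maps $\mathbb C\to U$ whose images contain $E$.*

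**Theorem 2.2.** *Let $D\subset\mathbb P^n$ be a simple normal crossing hypersurface of degree $\le n+1$. Then every countable subset of $\mathbb P^n\setminus D$ lies on an entire curve in $\mathbb P^n\setminus D$. In particular, there is an entire curve which omits $D$ and is dense in $\mathbb P^n$ in the classical topology.*

Thus the conclusion of the logarithmic Green–Griffiths–Lang conjecture fails for every simple normal crossing hypersurface of degree below $n+2$.

**Remark 2.1.** We do not prove that $U$ is dominable by $\mathbb C^n$ or is an Oka manifold. Nor do we know whether the hypothesis on unbreakable classes can be dropped. It is used only in Proposition 3.2.

## 3. Rational curves with two boundary points

Throughout this section, $(X,D)$ is an anticanonical pair.

### 3.1. Logarithmic deformations

Let $f:\mathbb P^1\to X$ be a morphism whose image meets $U$, and let $s_i$ be a local equation of $D_i$. In coordinates adapted to $D$, one sees that $f^*\mathcal T$ is the sheaf of sections $v$ of $f^*T_X$ such that $ds_i(v)$ is divisible by $s_i\circ f$ for each $i$. Hence
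$$H^0(f^*\mathcal T)=\{\text{first order deformations of $f$ preserving all the divisors } f^*D_i\}.\tag{1}$$

**Lemma 3.1.** *Let $a\in U$ be very general, and let $f:\mathbb P^1\to X$ be a non-constant morphism through $a$ such that $f^{-1}(D)$ has at most two points. Then $f^*\mathcal T$ is trivial, and $f^{-1}(D)$ has exactly two points.*

**Proof.** Consider all non-constant morphisms with $f^{-1}(D)\subset\{0,\infty\}$. Those with a given homology class and given divisors $f^*D_i$ form a constructible subset of $\operatorname{Hom}(\mathbb P^1,X)$. Partition these subsets into smooth irreducible locally closed subvarieties, called *strata*. There are countably many strata. By generic smoothness, a very general $a$ is a regular value of
$$\operatorname{ev}:S\to U,\qquad f\mapsto f(1),$$
for every stratum $S$.

Reparametrize the given $f$ so that it belongs to a stratum and $f(1)=a$. By (1), the global sections of $f^*\mathcal T$ generate its fiber at $1$. So all the summands of $f^*\mathcal T$ have non-negative degree. Their total degree is zero, and therefore the bundle is trivial.

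The set $f^{-1}(D)$ is non-empty because $D$ is ample. If it is a single point, we may assume that this point is $\infty$. Then $df((z-1)\partial_z)$ is a non-zero section of $f^*\mathcal T$ vanishing at $1$, which is impossible. $\square$

The proof also shows that $\operatorname{ev}:S\to U$ is generically finite whenever it is dominant, since $h^0(f^*\mathcal T)=n$.

For a very general point $a$, denote by $W_a\subset T_aX$ the linear span of the vectors $f'(1)$, where $f$ runs over the elements of all strata with $f(1)=a$.

### 3.2. The boundary map

Fix an unbreakable class $\beta$ and a very general point $a\in U$. Put
$$r_i=D_i\cdot\beta\ge0,\qquad r=\sum_i r_i=-K_X\cdot\beta\ge2.$$
In this subsection and the next, the indices with $r_i=0$ are omitted.

The morphisms $f:\mathbb P^1\to X$ of class $\beta$ with $f(\infty)=a$ are free. They form a non-empty smooth variety of pure dimension $r$. For such a morphism, $f^*D_i$ is the zero divisor of a monic polynomial $P_i(z)$ of degree $r_i$.

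A unique translation of $z$ makes the sum of the $r$ roots of $\prod_iP_i$ equal to zero. Let $M$ be the variety of morphisms normalized in this way. It is smooth of pure dimension $r-1$.

Let $V$ be the space of tuples of monic polynomials of degrees $r_i$ with total sum of roots zero. The non-leading coefficients make $V$ a vector space of dimension $r-1$. Define the *boundary map*
$$\Phi:M\to V,\qquad f\mapsto(P_i)_i .$$
The group $\mathbb C^*$ acts on $M$ by $(t\cdot f)(z)=f(z/t)$, and on $V$ by multiplying all roots by $t$. The weights on $V$ are positive, and $\Phi$ is equivariant.

Call $c=(P_i)_i\in V$ *bipolar* if $\prod_iP_i$ has exactly two distinct roots. Such elements exist because $r\ge2$.

**Lemma 3.2.** *The map $\Phi$ is a finite branched covering of $V\setminus\{0\}$. It is unramified over every bipolar element.*

**Proof.** By Lemma 3.1, $\Phi$ does not take the value $0$.

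The space of one-pointed stable maps of genus zero and class $\beta$ which send the marked point to $a$ is projective [7]. Each such map has a non-constant component through $a$, and this component is free. Since $\beta$ is unbreakable, the domain is irreducible and the map is birational onto its image. Thus $M$ is a principal $\mathbb C^*$-bundle over this projective space.

In particular, $M=\mathbb C^*\cdot K$ for a compact set $K\subset M$. As $0\notin\Phi(K)$ and the weights are positive, $\Phi:M\to V\setminus\{0\}$ is proper.

Let $Y$ be a connected component of a fiber. It is a compact analytic set. For $z$ close to $\infty$, the evaluation $f\mapsto f(z)$ sends $Y$ into a coordinate ball around $a$, and so is constant. Hence $Y$ is a point. A proper map with finite fibers between manifolds of equal dimension, with connected target, is a finite branched covering.

Finally, by (1), the kernel of $d\Phi$ at $f$ consists of sections of $f^*\mathcal T$ vanishing at $\infty$. If $\Phi(f)$ is bipolar, this kernel is zero by Lemma 3.1. $\square$

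### 3.3. A trace argument

For $f\in M$, let $\tau(f)\in T_aX$ be the derivative of $f$ at $\infty$ with respect to the coordinate $1/z$. Then $\tau(t\cdot f)=t\,\tau(f)$.

**Proposition 3.1.** *One has $\tau(f)\in W_a$ for every $f\in M$.*

**Proof.** Let $\lambda$ be a linear form on $T_aX$ which vanishes on $W_a$. For $j\ge1$, put
$$N_j(x)=\sum_{f\in\Phi^{-1}(x)}\lambda(\tau(f))^j,\qquad x\in V\setminus\{0\},$$
where preimages are counted with multiplicities. It suffices to prove that all the $N_j$ vanish identically, since power sums determine a finite collection of numbers.

The function $N_j$ is holomorphic and weighted homogeneous of weight $j$. So it extends over $0$ and is a polynomial. Write $V=V_1\oplus V_{>1}$, where $V_1$ is the subspace of weight one, and let $x\mapsto x_1$ be the projection to $V_1$. The ordinary degree of $N_j$ is at most $j$, and its homogeneous part $H$ of ordinary degree $j$ depends only on $x_1$.

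Let $c$ be bipolar. By Lemma 3.2, near $c$ the function $N_j$ is a sum of $j$-th powers of holomorphic functions. By the choice of $\lambda$, all these functions vanish at $c$. So $N_j$ vanishes at $c$ to order at least $j$, and consequently
$$N_j(x)=H(x_1-c_1).$$
In particular, $N_j$ depends only on $x_1$. Having weight $j$, it coincides with $H$. Therefore $H$ is invariant under translation by $c_1$. Being a polynomial, it is invariant under translation by every complex multiple of $c_1$.

It remains to check that the vectors $c_1$ span $V_1$. Identify $V_1$ with $\{(\sigma_i)_i:\sum_i\sigma_i=0\}$, where $\sigma_i$ is the sum of the roots of $P_i$. If there is only one index, then $V_1=0$. Otherwise, fix $i$, place the roots of $P_i$ at $r-r_i$, and place all the other roots at $-r_i$. This gives a bipolar element with
$$c_1=r_i\Bigl(r\,e_i-\sum_l r_le_l\Bigr),$$
where the $e_l$ are the standard basis vectors. These vectors span $V_1$.

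Thus $H$ is constant. Being homogeneous of positive degree, it is zero. $\square$

### 3.4. Sprays

**Proposition 3.2.** *Assume that the unbreakable classes span $H_2(X;\mathbb Q)$. Then there exist a non-empty Zariski open set $U_0\subset U$, a connected finite étale covering $\pi:Z\to U_0$, and holomorphic maps*
$$\sigma_j:Z\times\mathbb C\to U,\qquad\sigma_j(y,0)=\pi(y),\qquad j=1,\dots,p,$$
*with the following property. The vector fields $\xi_j$ on $Z$ defined by $d\pi(\xi_j)=\partial_t\sigma_j|_{t=0}$, together with their iterated Lie brackets, span $T_yZ$ at every point $y\in Z$.*

**Proof.** Choose finitely many dominant strata such that the span of the vectors $f'(1)$ over a general point has the largest possible dimension. Adding another stratum does not change this span over a general point. Since there are countably many strata, the span equals $W_a$ for very general $a$.

Over a small Zariski open set $U_0$, the chosen strata are finite and étale. Let $\pi:Z\to U_0$ be a connected Galois covering over which they split into sections. These sections are families $(f_{j,y})_{y\in Z}$, $j=1,\dots,p$, with $f_{j,y}(1)=\pi(y)$ and $f_{j,y}(\mathbb C^*)\subset U$. Put
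$$\sigma_j(y,t)=f_{j,y}(e^t).$$

The Galois group permutes the algebraic vector fields $\xi_j$. So the $\mathbb C(Z)$-span of these fields and their iterated brackets descends to a foliation on $X$, that is, a saturated involutive subsheaf $\mathcal F\subset T_X$. At a very general point $a$ we have $W_a\subset\mathcal F_a$.

Suppose that $\mathcal F$ has corank $q>0$. Let $B$ be the set where it is not a subbundle; this set has codimension $\ge2$. Let $L$ be the line bundle on $X$ extending $\det(T_X/\mathcal F)$ from $X\setminus B$.

Let $\beta$ be unbreakable. By Proposition 3.1, a curve of class $\beta$ is tangent to $\mathcal F$ wherever it passes through a very general point of $X$. By density, a general free curve $f$ of class $\beta$, which avoids $B$, is tangent to $\mathcal F$ everywhere. The Bott connection then gives a holomorphic connection on $f^*(T_X/\mathcal F)$. Hence $L\cdot\beta=0$.

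So $L$ is numerically trivial, and therefore trivial because $X$ is Fano. The inclusion $\det(T_X/\mathcal F)^*\subset\Omega^q_X$ on $X\setminus B$ now gives a non-zero holomorphic $q$-form, which extends to $X$. This contradicts $h^{q,0}(X)=h^q(X,\mathcal O_X)=0$.

Thus $\mathcal F=T_X$, and it remains to shrink $U_0$. $\square$

## 4. Extension of holomorphic maps

In this section we fix the data given by Proposition 3.2.

### 4.1. Chains of paths

On a neighborhood $\Omega$ of $Z\times\{0\}$ in $Z\times\mathbb C$, each $\sigma_j$ lifts to a holomorphic map $\varphi^j:\Omega\to Z$ with $\varphi^j(y,0)=y$. Shrink $\Omega$ so that the differentials $\partial_y\varphi^j$ are invertible on it, and write $\varphi^j_t=\varphi^j(\,\cdot\,,t)$.

Let $I\subset\mathbb C$ be a closed segment. Call two real analytic maps $\gamma,\gamma':I\to Z$ *adjacent* if, possibly after exchanging them,
$$\gamma'(z)=\varphi^j(\gamma(z),t(z))$$
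for some $j$ and some real analytic function $t:I\to\mathbb C$ with $(\gamma(z),t(z))\in\Omega$.

**Lemma 4.1.** *Any two real analytic maps $I\to Z$ are joined by a finite chain of real analytic maps in which consecutive members are adjacent.*

**Proof.** The two maps are homotopic, and continuous paths can be uniformly approximated by real analytic ones. So it suffices to prove the following: for each compact set $K\subset Z$, any two real analytic maps $I\to K$ whose distance is below a threshold depending only on $K$ are joined by a chain.

For small $t_1,\dots,t_m$, the composition $g=\varphi^{j_m}_{t_m}\circ\dots\circ\varphi^{j_1}_{t_1}$ is biholomorphic on a neighborhood of $K$, and
$$\partial_{t_1}\cdots\partial_{t_m}\,g^*\xi_j\big|_{t_1=\dots=t_m=0}=[\xi_{j_1},[\dots,[\xi_{j_m},\xi_j]\dots]].$$
By Proposition 3.2 and compactness, finitely many fields of the form $g^*\xi_j$ span $TZ$ near $K$.

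Each such field is the velocity at $s=0$ of the family $g^{-1}\circ\varphi^j_s\circ g$, which starts at the identity. Denote these families by $\psi^1_s,\dots,\psi^N_s$, and put
$$\Psi(y,s)=\psi^N_{s_N}\circ\dots\circ\psi^1_{s_1}(y)$$
for $y$ near $K$ and $s\in\mathbb C^N$ small. Then $\Psi(y,0)=y$, and $\partial_s\Psi(y,0)$ is surjective.

The Hermitian orthogonal complements of the kernels of $\partial_s\Psi(y,0)$ form a real analytic vector bundle. The map $(y,s)\mapsto(y,\Psi(y,s))$ is a real analytic diffeomorphism from a neighborhood of its zero section onto a neighborhood of the diagonal.

Hence, for close maps $\gamma,\gamma'$, we have $\gamma'(z)=\Psi(\gamma(z),s(z))$ with $s(z)$ real analytic. Writing $\Psi$ as a composition of maps $\varphi^j_t$ and their inverses gives the required chain. $\square$

### 4.2. Thickenings

Let $f$ be a holomorphic map to $U$ defined near a closed rectangle $R$. Embed $U$ as a closed submanifold of an affine space. By the Docquier–Grauert theorem (see [6, Chapter 3]), there is a holomorphic retraction $\varrho$ of a neighborhood of $U$ onto $U$. The bundle $f^*TU$ has a holomorphic frame $v_1,\dots,v_n$ near $R$. The map
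$$F(z,w)=\varrho\Bigl(f(z)+\sum_iw_iv_i(z)\Bigr)$$
is holomorphic near $R\times\{0\}\subset\mathbb C\times\mathbb C^n$. It satisfies $F(z,0)=f(z)$, and $\partial_wF(z,0)$ is invertible. We call $F$ a *thickening* of $f$.

### 4.3. Extension across a side

**Proposition 4.1.** *Let $R\subset R'$ be closed rectangles, where $R'$ is obtained from $R$ by moving one side outwards. Let $f$ be a holomorphic map to $U$ defined near $R$, with $f(R)\cap U_0\neq\emptyset$. Let $\Sigma\subset R$ be finite, and let $y\in U$.*

*Then $f|_R$ is a uniform limit of holomorphic maps $f_\nu$ to $U$, defined near $R'$, such that $f_\nu=f$ on $\Sigma$ and $y\in f_\nu(R')$.*

**Proof.** We may assume that $R=[a,b]\times[c,d]$ and $R'=[a,b']\times[c,d]$ with $b'>b$. Choose $a^-<a$, $b^+\in(b,b')$, and an open interval $J\supset[c,d]$ such that $f$ has a thickening $F$ over $[a^-,b^+]\times\overline J$.

Only finitely many points of this rectangle are sent outside $U_0$. So there is $x_0\in(b,b^+)$ such that $f$ maps the segment $I=\{x_0\}\times\overline J$ into $U_0$.

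Let $z_*$ be a point on the right side of $R'$. Let $\kappa$ be a chart from a ball in $\mathbb C^n$ into $U$ with $\kappa(0)=y$. For a generic and sufficiently short vector $v$, the map
$$g(z)=\kappa\bigl((z-z_*)v\bigr)$$
is defined near $[x_0,b'+1]\times\overline J$ and sends $I$ into $U_0$. We are going to glue $f$ to $g$.

*Step 1: families of entire curves along $I$.* Lift $f|_I$ and $g|_I$ to $Z$. By Lemma 4.1, the lifts are joined by a chain $\gamma_0,\dots,\gamma_m$. All the real analytic maps and functions involved extend holomorphically to a neighborhood of $I$.

We define holomorphic maps $\Gamma_l(z,w)$ to $Z$ near $I\times\{0\}$, with $\Gamma_l(z,0)=\gamma_l(z)$ and with $\partial_w\Gamma_l$ invertible. Let $\Gamma_0$ be the lift of $F$. For $l\ge1$ there are two cases.

- If $\gamma_l=\varphi^j(\gamma_{l-1},t)$, put
$$\Gamma_l=\varphi^j(\Gamma_{l-1},t),\qquad G_l(z,w,s)=\sigma_j\bigl(\Gamma_{l-1}(z,w),\,s\,t(z)\bigr).$$
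- If $\gamma_{l-1}=\varphi^j(\gamma_l,t)$, solve $\Gamma_{l-1}=\varphi^j(\Gamma_l,t)$ for $\Gamma_l$ by the implicit function theorem, and put
$$G_l(z,w,s)=\sigma_j\bigl(\Gamma_l(z,w),\,(1-s)\,t(z)\bigr).$$

Put $H_l=\pi\circ\Gamma_l$. In both cases $G_l$ is defined, with values in $U$, for *all* $s\in\mathbb C$, and
$$G_l(z,w,0)=H_{l-1}(z,w),\qquad G_l(z,w,1)=H_l(z,w).\tag{2}$$

Choose $x_0<x_1<\dots<x_{2m+1}<b^+$ close to $x_0$, and $\rho_0>0$ small. We require that all the above maps be defined for $z$ near $[x_0,x_{2m+1}]\times\overline J$ and $|w|\le\rho_0$, and that each $H_l(z,\cdot)$ be an embedding of this ball. We also require that $F$ be defined on $[a^-,b^+]\times\overline J$ for $|w|\le\rho_0$.

Cover the open rectangle $A=(a^-,b'+1)\times J$ by
$$A_0=(a^-,x_1)\times J,\qquad A_l=(x_{2l-2},x_{2l+1})\times J\quad(1\le l\le m),\qquad A_{m+1}=(x_{2m},b'+1)\times J .$$
Only consecutive members meet, and their intersections are
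$$C_l=A_l\cap A_{l+1}=(x_{2l},x_{2l+1})\times J,\qquad 0\le l\le m.$$

*Step 2: the linear problem.* Write $\mathcal H(\cdot)$ for the Banach space of bounded holomorphic maps to $\mathbb C^n$, and equip products with the maximum norm. We claim that there is a bounded linear operator
$$\Lambda:\prod_{l=0}^m\mathcal H(C_l)\to\prod_{l=0}^{m+1}\mathcal H(A_l),\qquad(c_l)\mapsto(w_l),$$
such that
$$w_l-w_{l+1}=c_l\ \text{ on }C_l,\qquad w_0|_\Sigma=0,\qquad w_{m+1}(z_*)=0.\tag{3}$$

Let $\theta_l$ be a smooth function of $\operatorname{Re}z$ which equals $0$ near $x_{2l}$ and $1$ near $x_{2l+1}$. Define a smooth map $b_l$ on $A_l$ to be $\theta_lc_l$ on $C_l$, to be $(\theta_{l-1}-1)c_{l-1}$ on $C_{l-1}$, and to be zero elsewhere. Then $b_l-b_{l+1}=c_l$ on $C_l$. So the derivatives $\partial b_l/\partial\bar z$ patch together to a bounded map on $A$. Subtracting its Cauchy transform from every $b_l$ gives a bounded linear solution of the first condition in (3).

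To obtain the other two conditions, take a polynomial $Q$ with zero set $\Sigma\cup\{z_*\}$. It has no zeros on the sets $\overline C_l$. Apply the above construction to $(c_l/Q)$, and multiply the result by $Q$.

*Step 3: approximate gluing.* By Runge's theorem, for $1\le l\le m$ there are polynomials $\chi_{l,\nu}$ which, as $\nu\to\infty$, tend uniformly to $0$ on $\overline C_{l-1}$ and to $1$ on $\overline C_l$. Put
$$F_{0,\nu}=F,\qquad F_{l,\nu}(z,w)=G_l(z,w,\chi_{l,\nu}(z))\quad(1\le l\le m).$$
The polynomial $\chi_{l,\nu}$ may be very large between $C_{l-1}$ and $C_l$. This causes no trouble: $G_l$ is entire in $s$, so $F_{l,\nu}$ is defined on $A_l\times\{|w|\le\rho_0\}$ for every $\nu$.

For the last piece, put $T(z)=\partial_w(\kappa^{-1}\circ H_m)(z,0)$. Choose a polynomial matrix $P(z)$ such that
$$\|T^{-1}P-\operatorname{Id}\|\le\frac1{8\|\Lambda\|}\quad\text{on }\overline C_m ,$$
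and put, independently of $\nu$,
$$F_{m+1,\nu}(z,w)=\kappa\bigl((z-z_*)v+P(z)w\bigr).$$

On $C_l$, define holomorphic maps $u_{l,\nu}$ and $v_{l,\nu}$ by
$$F_{l,\nu}(z,w)=H_l\bigl(z,w+u_{l,\nu}(z,w)\bigr),\qquad F_{l+1,\nu}(z,w)=H_l\bigl(z,w+v_{l,\nu}(z,w)\bigr).\tag{4}$$

The map $v_{m,\nu}$ does not depend on $\nu$. It vanishes at $w=0$, and its derivative there is $T^{-1}P-\operatorname{Id}$. Fix $\rho<\rho_0/2$ so small that $F_{m+1,\nu}$ is defined on $A_{m+1}\times\{|w|\le\rho\}$, and that $v_{m,\nu}$ has Lipschitz constant at most $1/(4\|\Lambda\|)$ in $w$ on this ball.

By (2), all the other maps $u_{l,\nu},v_{l,\nu}$ are defined for $|w|\le2\rho$ when $\nu$ is large, and they tend uniformly to zero. By the Cauchy estimates, they eventually satisfy the same Lipschitz bound on $|w|\le\rho$.

*Step 4: exact gluing.* On the closed ball of radius $\rho$ in $\prod_l\mathcal H(A_l)$, consider the map
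$$\Theta_\nu\bigl((w_l)_l\bigr)=\Lambda\Bigl(\bigl(v_{l,\nu}(z,w_{l+1}(z))-u_{l,\nu}(z,w_l(z))\bigr)_{0\le l\le m}\Bigr).$$
For large $\nu$ it has Lipschitz constant at most $1/2$, and $\Theta_\nu(0)\to0$. So it has a fixed point $(w_l)_l$ of norm at most $2\|\Theta_\nu(0)\|$.

By (3) and (4), the maps $z\mapsto F_{l,\nu}(z,w_l(z))$ agree on the overlaps. They define a holomorphic map $f_\nu:A\to U$. On $R$ we have $f_\nu(z)=F(z,w_0(z))$, which tends uniformly to $f$. Finally, (3) gives $f_\nu=f$ on $\Sigma$ and $f_\nu(z_*)=y$. $\square$

## 5. Proof of the density and approximation statements

### 5.1. Proof of Theorem 2.1

Enlarge $E$ if necessary, so that $E=\{y_1,y_2,\dots\}$, and fix $\varepsilon>0$.

Suppose first that $f$ is holomorphic near a closed rectangle $R_0$. Take a thickening $F$, and put $f_0=F(\,\cdot\,,w)$ for a small generic $w$. Then $f_0$ is $\varepsilon$-close to $f$ on $R_0$, and $f_0(R_0)$ meets $U_0$.

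Move the four sides outwards in turn, each time by one unit. This gives rectangles $R_0\subset R_1\subset\dots$ which exhaust $\mathbb C$. By Proposition 4.1, we find inductively holomorphic maps $f_j$ to $U$ defined near $R_j$, and points $z_j\in R_j$, such that

- $f_j$ is $2^{-j}\varepsilon$-close to $f_{j-1}$ on $R_{j-1}$;
- $f_j(z_i)=y_i$ for all $i\le j$;
- $f_j(R_j)$ meets $U_0$, which holds as soon as the approximation is close enough.

The metric on $U$ is complete. So the maps $f_j$ converge locally uniformly to a holomorphic map $\mathbb C\to U$. Its image contains $E$, and it is $2\varepsilon$-close to $f$ on $R_0$.

Now let $f$ be holomorphic on an open disc $\Delta'\supset\overline\Delta$. Take a conformal map $h$ of $\Delta'$ onto an open square, and a closed rectangle $R_0$ in this square whose interior contains $h(\overline\Delta)$. By the case already treated, $f\circ h^{-1}$ is approximated on $R_0$ by a holomorphic map $\widetilde f:\mathbb C\to U$ whose image contains $E$.

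Approximate $h$ on $\overline\Delta$ by a non-constant polynomial $\widetilde h$. Then $\widetilde f\circ\widetilde h$ approximates $f$ on $\overline\Delta$. Since $\widetilde h$ is surjective, this map has the same image as $\widetilde f$. $\square$

### 5.2. Proof of Theorem 2.2

Let $E\subset\mathbb P^n\setminus D$ be countable. Add to $D$ a collection of $n+1-\deg D$ very general hyperplanes. They avoid $E$, and by Bertini's theorem the resulting divisor $D'$ has simple normal crossings.

The pair $(\mathbb P^n,D')$ is anticanonical, and the class of a line is unbreakable. Theorem 2.1 gives an entire curve in $\mathbb P^n\setminus D'$ which contains $E$. For the last assertion, take $E$ dense. $\square$

## 6. Further consequences

**Corollary 6.1.** *Under the hypotheses of Theorem 2.1, any two points of $U$ lie on one entire curve in $U$. In particular, the Kobayashi pseudodistance of $U$ vanishes identically.* $\square$

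**Corollary 6.2.** *Let $G$ be a polynomial of degree $N$ in $N\ge4$ variables. Assume that its homogenization defines a smooth hypersurface in $\mathbb P^N$ which is transversal to the hyperplane at infinity. Then the equation $G(f_1,\dots,f_N)=0$ has a solution in entire functions whose image is dense in $\{G=0\}$.*

**Proof.** Let $X$ be the projective hypersurface. By adjunction, its section at infinity is a smooth anticanonical divisor. By the Lefschetz theorem, $X$ has Picard number one. Apply Theorem 2.1 to a dense countable set $E$. $\square$
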